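# Extremal mappings of $L^p$ and exponential distortion with prescribed boundary values are diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin and Yao proved that the exponential and $L^p$ mean distortions have unique, diffeomorphic minimisers in each homotopy class of homeomorphisms between analytically finite Riemann surfaces. We extend this to surfaces with boundary and prescribed boundary values, and to a wide class of metrics and integrands. For the disc this proves the conjectured existence of a unique diffeomorphic minimiser for the integrands $t^p$ ($1<p<\infty$) and $e^{pt}$ ($p>0$). The boundary need not be convex or smooth.

## 1. Introduction

For a real $2\times2$ matrix $A$ with $\det A>0$ put $K(A)=|A|^2/(2\det A)$, using the Hilbert–Schmidt norm, and put $K(0)=1$. A sense-preserving homeomorphism $f\in W^{1,1}_{\rm loc}$ has *finite distortion* if $Df=0$ almost everywhere on $\{J_f=0\}$. We write $K_f=K(Df)$ and study
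$$E(f)=\int_X\Psi(K_f)\,d\sigma$$
for maps $f:X\to Y$ between Riemann surfaces, where $\sigma$ is a conformal metric on $X$.

### 1.1 Previous results

Suppose $X,Y$ are analytically finite and $\sigma$ is hyperbolic. The main theorem of Martin and Yao [MY1] says that for $\Psi=e^{pt}$ each homotopy class contains a unique minimiser, and that it is a diffeomorphism. In [MY2] they obtain the same result for $\Psi=t^p$.

The corresponding statement for the unit disc $\mathbb D$, with Euclidean area and prescribed boundary values, is Conjecture 1.1 of [MY3]. It goes back to Astala, Iwaniec, Martin and Onninen [AIMO], who proved the case $\Psi=t$; see also [IMO]. To my knowledge, the best results on it are the following.

* For $\Psi=t^p$, Martin and Yao [MY3, Theorem 6] find a minimiser in an enlarged class. It is a diffeomorphism of $\mathbb D$ onto a *subdomain* of $\mathbb D$. The complement may contain "hairs", which are continua that the inverse map collapses to boundary points. Uniqueness is proved if there are no hairs.
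* For $\Psi=e^{pt}$ a homeomorphic minimiser exists. It is known to be smooth under an additional assumption, such as higher integrability or a Hamilton sequence condition [MY1, MY3]. In [MY1] it is suggested that a holomorphic Ahlfors–Hopf differential may not always exist.
* Conditional uniqueness theorems appear in [MY4] and [Z].
* For $\Psi$ of linear growth, Guerra and Tione [GuT] prove $C^1$ regularity of orientation-preserving stationary points of the inverse problem.

The recent paper [MY6] treats a different problem, with the infinite-area hyperbolic weight on $\mathbb D$.

### 1.2 The new result

**Surfaces.** A *finite surface* is a hyperbolic Riemann surface $X$ obtained from a closed Riemann surface $\hat X$ by deleting finitely many (possibly no) pairwise disjoint points and closed Jordan discs. Closures and boundaries are taken in $\hat X$, which carries a fixed smooth conformal metric $\hat\sigma$. Let $X^*$ be $\overline X$ with the punctures removed.

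**Metrics.** Let $\sigma=\eta|dz|^2$ be a smooth conformal metric on $X$, with area element $d\sigma=\eta\,dA$ and curvature $\kappa$. We assume
$$\sigma(X)<\infty,\qquad \sigma\ge c\,\hat\sigma\ \text{ for some }c>0,\qquad \int_X\kappa^+\,d\sigma<\infty. \tag{W}$$
Examples are the Euclidean metric of a bounded domain, any metric that is smooth and positive near $\overline X$, and the hyperbolic metric of an analytically finite surface.

**Integrands.** Let $\Psi\in C^\infty[1,\infty)$ satisfy $\Psi>0$, $\Psi'>0$ and $\Psi''\ge0$. Put $\gamma(t)=t\Psi''(t)/\Psi'(t)$. We assume that for some $c_0,C_0>0$ and $T\ge2$,
$$\gamma\ge c_0\ \text{ on }[T,\infty),\qquad(\log^+\Psi')^2\le C_0\Psi. \tag{G}$$
We also assume one of the two conditions
$$\text{(P)}\quad \gamma\text{ is bounded};\qquad\qquad \text{(E)}\quad \int_1^\infty\frac{\Psi'(t)}{t\,\Psi(t)}\,dt=\infty .$$
Thus $t^p$ with $p>1$ falls under (P). The functions $e^{pt}$ with $p>0$ fall under (E), as do integrands equal to $e^{t/\log t}$ for large $t$.

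**Maps.** Consider sense-preserving homeomorphisms $\overline X\to\overline Y$ that take $X$ onto $Y$. Two of them are *equivalent* if they agree on $\partial X$ and their restrictions $X^*\to Y^*$ are homotopic relative to the boundary curves. For Jordan domains this means equality of boundary values. For analytically finite surfaces it means homotopy. Let $\mathcal F(f_0)$ be the set of homeomorphisms that are equivalent to $f_0$ and have finite distortion in $X$.

**Theorem.** *Let $X,Y$ be finite surfaces. Assume (W), (G), and (P) or (E). Let $f_0$ be a homeomorphism as above, of finite distortion, with $E(f_0)<\infty$. Then $E$ has exactly one minimiser $f$ in $\mathcal F(f_0)$, and $f$ is a $C^\infty$ diffeomorphism of $X$ onto $Y$. With $h=f^{-1}$, the Ahlfors–Hopf differential*
$$\Phi=\Psi'(K_h)\,\eta(h)\,h_w\overline{h_{\bar w}}\;dw^2 \tag{1.1}$$
*is holomorphic on $Y$, and it is integrable in case (P). For every $g\in\mathcal F(f_0)$,*
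$$E(g)\ge E(f)+\int_X\frac{\Psi'(K_f)}{2K_f}\Big(K\big(Dg\,(Df)^{-1}\big)-1\Big)\,d\sigma. \tag{1.2}$$

This contains the existence, uniqueness and smoothness theorems of [MY1] and [MY2] for homeomorphisms and $\Psi=e^{pt}$ or $\Psi=t^p$, $p>1$. It also has the following consequences.

**Corollary 1.** *Let $X,Y\subset\mathbb C$ be bounded Jordan domains, and let $\Psi=t^p$ with $p>1$, or $\Psi=e^{pt}$ with $p>0$. If a boundary homeomorphism has a homeomorphic extension of finite distortion with $\int_X\Psi(K_f)\,dA<\infty$, then exactly one such extension minimises this integral. It is a smooth diffeomorphism of $X$ onto $Y$.*

**Corollary 2.** *For the same $\Psi$ and any $a\in\mathbb D$, the integral $\int_{\mathbb D}\Psi(K_f)\,dA$ has a unique minimiser among homeomorphisms of $\overline{\mathbb D}$ of finite distortion with $f|_{\partial\mathbb D}=\mathrm{id}$ and $f(0)=a$. It is a diffeomorphism away from $0$.*

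Corollary 2 concerns Teichmüller's displacement problem, for which [MY5] gave $L^p$ minimisers in a weak class.

**Corollary 3.** *Let $\Psi$ be as in the Theorem. On arbitrary Riemann surfaces with an arbitrary smooth conformal metric, let $f$ be a homeomorphism of finite distortion and locally finite energy. If $f$ minimises $E$ against homeomorphic modifications supported in small discs, then $f$ is a smooth diffeomorphism.*

The Theorem is false for $\Psi=t$, since the problem in Corollary 2 then has no minimiser when $a\ne0$ [M]. A similar contrast between $p=1$ and $p>1$ was found for round annuli in [MM]. We make no claim for integrands such as $t\log(e+t)$ or $e^{\sqrt t}$, which lie outside our hypotheses.

### 1.3 Method

We solve the problem on closed surfaces by the continuity method, and then on right-angled polygons by reflection. We exhaust $X$ by such polygons and pass to a limit. The main new step, in §6, shows that this limit has no hairs. In natural coordinates of $\Phi$ the distortion satisfies an equation resembling $(1/K)_{xx}-K_{yy}=0$. This equation carries integral bounds for $K$ along vertical trajectories, so a hair cannot end inside $Y$.

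Several ingredients are borrowed. The ellipticity of (2.1) and the use of the metric $\Psi'(K)\sigma$ are due to Martin and Yao [MY1]. Identity (2.3) is the Bochner formula for harmonic maps, as in [SY], applied to that metric. The length–area method of §3 and approximation by polygons go back to Reich and Strebel [RS]; the former was applied to mean distortion in [MY4]. The limiting argument in §7 is in the spirit of [BLMM]. The proofs below do not rely on the theorems of [MY1]–[MY6].

We use two standard facts.

**(F1)** A finite surface is conformally equivalent, homeomorphically up to the boundary, to a punctured compact bordered surface with analytic boundary. This follows from Carathéodory's theorem applied to a collar of each boundary curve.

**(F2)** Suppose a homeomorphism has finite, integrable distortion off finitely many analytic arcs and points. Then it is in $W^{1,1}_{\rm loc}$ across them, because it is continuous and $|Df|=(2K_fJ_f)^{1/2}$ is locally integrable.

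In §§2–4 the only growth condition used is (G).

## 2. Stationary maps

Let $f$ be a sense-preserving $C^2$ diffeomorphism between open subsets of $X$ and $Y$. Put $h=f^{-1}$, $\mu=f_{\bar z}/f_z$ and $K=K_f=K_h\circ f$. We use $w=f(z)$ to transfer functions between the two sets.

Call $f$ *stationary* if the first variation of $E$ vanishes for compactly supported variations. Variations of the target show that this is equivalent to the holomorphy of (1.1). Variations of the source show that it is also equivalent to
$$(\eta P)_{\bar z}=\eta\,\big(\Psi(K)\big)_z,\qquad P=\Psi'(K)\frac{2\bar\mu}{1-|\mu|^2}. \tag{2.1}$$
These are the usual inner variational equations; compare [MY1, §2.1].

**Lemma 2.1.** *Stationary maps are smooth. Suppose $f_n$ is stationary for $\sigma_n$, where $\sigma_n\to\sigma$ in $C^\infty_{\rm loc}$. Suppose the $K_{f_n}$ are locally uniformly bounded, and $f_n$ converges locally uniformly to an injective map $f$. Then $f_n\to f$ in $C^\infty_{\rm loc}$, and $f$ is a stationary diffeomorphism.*

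*Proof.* Write $K=\cosh s$ and $\psi(s)=\Psi(\cosh s)$. Then $|\mu|=\tanh(s/2)$, $|P|=\psi'(s)$ and $\psi''\ge\Psi'(K)\cosh s$. Hence $\mu\mapsto P$ is a diffeomorphism $\mathbb D\to\mathbb C$. Also $\Psi(K)=H(P)$ for a smooth real function $H$ with $|\nabla H|=\psi'/\psi''\le\tanh s$. Equation (2.1) becomes
$$P_{\bar z}-H_{\bar P}\,\overline{P_{\bar z}}=H_PP_z-(\log\eta)_{\bar z}P .$$
Where $\tanh s\le k<1$ we have $|H_P|=|H_{\bar P}|\le k/2$. Solving for $P_{\bar z}$ gives
$$P_{\bar z}=a_1(P)P_z+a_2(P)\overline{P_z}+a_3(z,P),\qquad |a_1|+|a_2|\le\frac k{2-k}<1,$$
with smooth coefficients.

Since $P$ is bounded, the $L^q$ theory of Beltrami equations [AIM] bounds $P$ in $W^{1,q}_{\rm loc}$ for some $q>2$, and hence in a Hölder space. Schauder theory then gives smoothness and local bounds for all derivatives of $P$. The same follows for $\mu$ and for the map itself. The limit $f$ is an injective solution of a Beltrami equation with smooth coefficient, so it is a diffeomorphism. Equation (2.1) passes to the limit. ∎

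Let $f$ be stationary. On the set $\{K>1\}=\{\Phi\ne0\}$ define
$$u=-\log|\mu|,\qquad V=\log\Psi'(K),\qquad\text{so that } K=\coth u .$$
In *natural coordinates*, where $\Phi=(dx+i\,dy)^2$, formula (1.1) says
$$h^*\sigma=\alpha^2dx^2+\beta^2dy^2,\qquad \Psi'(K)(\alpha^2-\beta^2)=4 . \tag{2.2}$$
Thus $\alpha=2e^{-V/2}\cosh(u/2)$ and $\beta=2e^{-V/2}\sinh(u/2)$.

A metric $a^2dx^2+b^2dy^2$ has curvature form $-[(b_x/a)_x+(a_y/b)_y]\,dx\,dy$. So $e^Vh^*\sigma$ has curvature form $-\frac12(u_{xx}+u_{yy})\,dx\,dy$. By the formula for a conformal change of metric, this form also equals $\kappa\,d\sigma-\frac12\Delta_zV\,dA_z$. Therefore
$$\Delta_zV\,dA_z-\Delta_wu\,dA_w=2\kappa\,d\sigma. \tag{2.3}$$

**Lemma 2.2.** *Let $f$ be stationary on a coordinate disc $B$. Then $\sup_{\frac12B}K$ is bounded in terms of $B$, $c_0$, $C_0$, $T$, $\Psi'(T)$, $\|\nabla\log\eta\|_{L^\infty(B)}$ and $\int_B\Psi(K)\,dA$.*

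*Proof.* Put $F=\nabla\log\eta$ and $M=J_f(Df^{\,t}Df)^{-1}$, so that $0<M\le2K\,I$. In the coordinate $z$, (2.3) reads $\operatorname{div}(\nabla V-M\nabla u+F)=0$. We have
$$\nabla u=-\frac{\nabla K}{K^2-1},\qquad \nabla V=\frac{\gamma(K)}K\nabla K .$$
Hence on $\{K>T\}$,
$$\operatorname{div}(\mathcal A\nabla V+F)=0,\qquad \mathcal A=I+\frac{K\,M}{\gamma(K)(K^2-1)},\qquad I\le\mathcal A\le\Big(1+\frac3{c_0}\Big)I .$$
Put $\mathcal A=I$ elsewhere.

Fix a smooth function $\omega$ that vanishes on $(-\infty,\log\Psi'(T)+1]$, satisfies $0\le\omega',\omega''\le1$, and has $\omega'=1$ near $+\infty$. Then $v=\omega(V)$ satisfies, on all of $B$,
$$\operatorname{div}\big(\mathcal A\nabla v+\omega'(V)F\big)=\omega''(V)\big(\mathcal A\nabla V\cdot\nabla V+F\cdot\nabla V\big)\ge-\tfrac14|F|^2 .$$
The local maximum estimate for subsolutions [GT, Theorem 8.17] gives $\sup_{\frac12B}v\le C(1+\|v\|_{L^2(B)})$. By (G), $v^2\le C(1+\Psi(K))$. Finally, $V\ge\log\Psi'(T)+c_0\log(K/T)$ where $K\geq T$, so the bound on $v$ gives a bound on $K$. ∎

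## 3. Stationary maps with integrable differential are minimisers

Let $\Phi\not\equiv0$ be an integrable holomorphic quadratic differential on a finite surface $Y$. In this section lengths and areas are measured in the metric $|\Phi|$, and $\|\Phi\|$ is the total area.

A *trajectory* is a maximal curve $x=\text{const}$ in $Y\setminus\{\Phi=0\}$. At a zero of order $m$ there are $m+2$ vertical *prongs*. A *vertical geodesic* is a curve made of vertical arcs which, at any zero it meets, enters along one prong and leaves along another. We use the following classical fact [S, §§14, 16].

**(S)** For a nonzero holomorphic quadratic differential on a simply connected surface, every arc of a vertical geodesic is a shortest curve between its endpoints.

Call a trajectory *complete* if its unit-speed parametrisation is defined on all of $\mathbb R$; it may be periodic. Call it a *cross-cut* if it has finite length and converges at both ends to points of boundary curves.

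**Lemma 3.1.**

(a) *Almost every point lies on a complete trajectory or on a cross-cut.*

(b) *A lift of a cross-cut to the universal cover of $Y^*$ has distinct endpoints. No curve in the interior with the same endpoints is shorter.*

(c) *If a homeomorphism $\zeta:\overline Y\to\overline Y$ is equivalent to the identity and lies in $W^{1,1}_{\rm loc}(Y)$, then $\int_Y|\zeta_y|\,dx\,dy\ge\|\Phi\|$.*

*Proof.* By (F1) we may assume the boundary is analytic. The unit vertical vectors form a double cover of $Y\setminus\{\Phi=0\}$. It carries a finite measure $\mathfrak m$, which the vertical flow $\varphi_t$ preserves wherever the flow is defined.

(a) At a puncture $\Phi$ has at most a simple pole. So only countably many trajectories run into zeros or punctures, and we discard them. Trajectories with exactly one finite end fill a null set. Indeed, their portions at distance in $[j,j+1)$ from that end, for $j=1,2,\dots$, are disjoint and have equal measure.

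On the union of the trajectories of finite length, Fubini's theorem and invariance of $\mathfrak m$ give
$$\int F\,d\mathfrak m=\int\overline F\,d\mathfrak m\qquad(F\ge0), \tag{3.1}$$
where $\overline F$ is the mean of $F$ over the trajectory. Let $F$ be the speed of the flow in a smooth conformal metric on $\overline Y$. Then $F\in L^2(\mathfrak m)\subset L^1(\mathfrak m)$. So almost every trajectory of finite length is also rectifiable in that metric, and converges at both ends. By maximality the limits lie on boundary curves.

(b) Let $\ell(r)$ be the length of the coordinate semicircle of radius $r$ about a boundary point. By Cauchy–Schwarz, $\int_0\ell(r)^2\,dr/r<\infty$. Hence there are arbitrarily small semicircles of arbitrarily small length.

The lifted cross-cut and any competing curve both cross these semicircles near their ends. Join them along the semicircles, apply (S), and let the semicircles shrink. This proves minimality. If the two endpoints coincided, joining the two ends of the cross-cut in this way would show that it has length zero.

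(c) Lift $\zeta$ to a map $\tilde\zeta$ that commutes with the deck group and fixes the lifted boundary curves pointwise. The map $\zeta$ is locally absolutely continuous on almost every trajectory. Put $F=|\zeta_y|$. By (b), $\overline F\ge1$ on almost every cross-cut. So (3.1) gives the required inequality on the union of the cross-cuts.

Let $Q$ be the set of vectors on complete trajectories. The distance $d(w)$ from a lift $\tilde w$ to $\tilde\zeta(\tilde w)$ is a finite function on $Y$. By (S), for almost every $v\in Q$,
$$\int_0^LF(\varphi_tv)\,dt\ge\big(L-d(v)-d(\varphi_Lv)\big)^+ .$$
Integrating over $Q$ and dividing by $L$ gives
$$\int_QF\,d\mathfrak m\ge\mathfrak m(Q)-2\int_Q\min(1,d/L)\,d\mathfrak m .$$
Now let $L\to\infty$. ∎

**Proposition 3.2.** *Suppose $f\in\mathcal F(f_0)$ is stationary on $X$, $E(f)<\infty$, and its differential $\Phi$ is integrable. Then (1.2) holds, and $f$ is the unique minimiser.*

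*Proof.* Let $g\in\mathcal F(f_0)$ and $\zeta=g\circ h$. By convexity,
$$\Psi(K_g)\ge\Psi(K_f)+\Psi'(K_f)(K_g-K_f). \tag{3.2}$$
If $\Phi\equiv0$, then $f$ is conformal and (1.2) follows.

Otherwise, use natural coordinates at $w$ and at $\zeta(w)$. Where $J_\zeta>0$ we have
$$2\alpha\beta K_g=\frac{\beta^2|\zeta_x|^2+\alpha^2|\zeta_y|^2}{J_\zeta},\qquad 2\alpha\beta K_f=\alpha^2+\beta^2 .$$
So (2.2) gives
$$\Psi'(K_f)(K_g-K_f)\,\alpha\beta=2\Big(\frac{|\zeta_y|^2}{J_\zeta}-1\Big)+\Psi'(K_f)\,\beta^2(K_\zeta-1). \tag{3.3}$$
Where $D\zeta=0$, read $|\zeta_y|^2/J_\zeta$ as $0$. Then (3.3) holds with $\ge$, because $(\alpha-\beta)^2\le\alpha^2-\beta^2$.

Since $\zeta$ is injective, $\int J_\zeta\,dx\,dy\le\|\Phi\|$. Lemma 3.1(c) and Cauchy–Schwarz then give $\int|\zeta_y|^2/J_\zeta\,dx\,dy\ge\|\Phi\|$. Integrate (3.2) and (3.3), using $d\sigma=\alpha\beta\,dx\,dy$ and $\beta/\alpha\ge1/(2K_f)$. This proves (1.2).

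If $E(g)=E(f)$, then $\zeta_{\bar w}=0$ almost everywhere. By Weyl's lemma $\zeta$ is a conformal automorphism of $Y$. It either fixes a boundary curve pointwise or has a lift commuting with a Fuchsian group of finite coarea. In both cases it is the identity. ∎

## 4. Closed surfaces and polygons

**Proposition 4.1.** *Let $\Sigma,\Sigma'$ be closed Riemann surfaces of genus at least $2$, and let $\sigma$ be any smooth conformal metric on $\Sigma$. Every homotopy class of sense-preserving homeomorphisms $\Sigma\to\Sigma'$ contains a stationary diffeomorphism. It is the unique minimiser.*

*Proof.* Choose a diffeomorphism in the class, with Beltrami coefficient $\mu_1$. Let $\Sigma_t$ be $\Sigma$ with the conformal structure $t\mu_1$, so that $\Sigma_1\cong\Sigma'$. Let $I$ be the set of $t\in[0,1]$ for which there is a stationary diffeomorphism $\Sigma\to\Sigma_t$ homotopic to the identity. Then $0\in I$. By Proposition 3.2 it suffices to show that $I$ is closed and open.

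*Closed.* By Proposition 3.2, these maps have energy at most that of $\mathrm{id}:\Sigma\to\Sigma_t$, which is bounded in $t$. By Lemma 2.2 they are uniformly quasiconformal. If $t_n\in I$ and $t_n\to t$, their normalised lifts to $\mathbb D$ have a convergent subsequence. The limit is the lift of a quasiconformal map $\Sigma\to\Sigma_t$ homotopic to the identity. It is stationary by Lemma 2.1.

*Open.* Let $f$ be stationary for $t_0$. For small vector fields $v$ of class $C^{2,1/2}$ put $f_v=\exp(v)\circ f$. The Euler–Lagrange operator of $v\mapsto E(f_v)$, with target $\Sigma_t$, is a smooth map of $(t,v)$ into $C^{0,1/2}$. It vanishes at $(t_0,0)$. Its derivative in $v$ there is a symmetric second-order operator $L$ with smooth coefficients.

For smooth $v$ we have $K_{\exp(sv)}=1+2s^2|\bar\partial v|^2+O(s^3)$ on $\Sigma_{t_0}$. So (1.2) gives
$$\langle Lv,v\rangle=\frac{d^2}{ds^2}\Big|_{s=0}E(f_{sv})\ge c\|\bar\partial v\|_{L^2}^2\ge c'\|v\|^2_{W^{1,2}} .$$
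The last inequality holds because $\Sigma_{t_0}$ has no nonzero holomorphic vector field.

Testing with rapidly oscillating fields shows that $L$ satisfies the strict Legendre–Hadamard condition. By the Lax–Milgram lemma and Schauder theory for elliptic systems [Mo, Chapter 6], $L:C^{2,1/2}\to C^{0,1/2}$ is an isomorphism. The implicit function theorem gives stationary diffeomorphisms for $t$ near $t_0$. ∎

**Proposition 4.2.** *In the setting of the Theorem, suppose $\partial X\neq\emptyset$. There are domains $X_n\Subset X$ exhausting $X$, and homeomorphisms $f_n$ equivalent to $f_0$, with the following properties.*

1. *$f_n$ is stationary on $X_n$ and maps it onto $Y_n=f_0(X_n)$.*
2. *$\int_{X_n}\Psi(K_{f_n})\,d\sigma\le E(f_0)$.*
3. *$\operatorname{dist}(f_n^{-1},f_0^{-1})\le1/n$ on $\overline Y\setminus Y_n$.*

*Proof.* **Polygons.** Each end of $X$ has a neighbourhood conformal to a cylinder $\{0<\operatorname{Re}s<L\}/2\pi i\mathbb Z$, where $L\le\infty$ and the end lies at $\operatorname{Re}s=L$. Take $\ell<L$ tending to $L$ as $n\to\infty$, and then a large even integer $m$. Delete $\{\operatorname{Re}s\ge\ell\}$ and the closed discs of radius $\sqrt2\pi/m$ centred at the points $\ell+2\pi ij/m$. Adjacent circles meet orthogonally.

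Doing this at every end leaves a domain $X_n$. Each of its boundary components is a cycle of $m$ circular arcs, the *edges*, meeting at interior angles $\pi/2$. Choose $m$ so that the edges have diameter less than $1/(2n)$. Colour the edges alternately $1$ and $2$.

**Reflection.** In $\overline X_n\times(\mathbb Z/2)^2$, identify $(z,\epsilon)$ with $(z,\epsilon+e_i)$ whenever $z$ lies on an edge of colour $i$. The result is a closed Riemann surface $\Sigma$ with four faces, on which $e_1,e_2$ act as anticonformal reflections. Its Euler characteristic is $4\chi(X_n)$ minus the number of corners, which is negative for large $m$. Near an edge or a corner, a Möbius chart takes $X_n$ to a half-plane or a quadrant. Hence $\sigma$ extends to an invariant metric on $\Sigma$ with positive Lipschitz density.

Build $\Sigma'$ in the same way from $\overline Y_n$ and the images of the edges. Here we use (F1) along the edges, and the square root of a half-disc coordinate at the images of the corners. Then $f_0$ extends to an equivariant homeomorphism $G:\Sigma\to\Sigma'$. By (F2) it has finite distortion, and $E(G)\le4E(f_0)$.

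Mollifying and averaging gives smooth invariant metrics $\sigma_j$ on $\Sigma$ whose logarithmic densities are uniformly Lipschitz. They converge to $\sigma$ uniformly, and smoothly inside the faces. Let $F_j$ be the minimiser for $\sigma_j$ homotopic to $G$. By uniqueness $F_j$ is equivariant. By Lemma 2.2 the $F_j$ are uniformly quasiconformal.

A subsequence converges to an equivariant homeomorphism $F$ homotopic to $G$. By Lemma 2.1, $F$ is stationary in the open faces. By Fatou's lemma $E(F)\le E(G)$, and each face carries a quarter of this energy.

**Faces and edges.** The homeomorphism $\tau=G^{-1}F$ is equivariant and homotopic to the identity. It has a lift $\tilde\tau$ to $\mathbb D$ that commutes with the deck group. This lift is unique, because the deck group has trivial centre. If $r$ is a lift of a reflection, then $r\tilde\tau r^{-1}$ is another such lift. So $r$ commutes with $\tilde\tau$.

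The mirrors of the lifted reflections are hyperbolic lines. They cut $\mathbb D$ into convex tiles, which are the lifts of the faces. The map $\tilde\tau$ preserves each mirror, so it fixes their crossing points and preserves each lifted edge. Being sense-preserving, it also preserves each tile. The geodesic homotopy therefore deforms $\tau|_{\overline X_n}$ to the identity through self-maps of $\overline X_n$ that take each edge into itself.

**Extension.** Attach a thin collar $\partial X_n\times[0,1]$ in $X\setminus X_n$. With $s$ a linear parameter on each edge, put $\tau(s,t)=((1-t)\tau(s)+ts,\,t)$ in the collar. Put $\tau=\mathrm{id}$ beyond it. The same formula extends the homotopy. Thus $\tau$ becomes a homeomorphism of $\overline X$ that is equivalent to the identity and moves points outside $X_n$ by at most $1/n$. Take $f_n=f_0\circ\tau$. ∎

## 5. Passing to the limit

Extend $f_0$ to a homeomorphism $\hat X\to\hat Y$ over the deleted discs. We use the same extension for all maps equivalent to $f_0$. In a local coordinate $z$, put $R_j=\{e^{-j-1}<|z|<e^{-j}\}$. The next lemma is a form of the Courant–Lebesgue lemma.

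**Lemma 5.1.** *Let $k_n,k:S\to S'$ be homeomorphisms of closed Riemann surfaces. Suppose $k_n$ is smooth on an open set $\Omega_n$, and $\sup_{S\setminus\Omega_n}\operatorname{dist}(k_n,k)\to0$. If $S$ is a sphere, suppose also that all $k_n$ agree with $k$ at three fixed points. Assume the following in a coordinate centred at each point of $S$: for all $\varepsilon>0$ and $j_0$ there is $j_1$ such that, for all large $n$,*
$$\min_{j_0\le j\le j_1}\int_{R_j\cap\Omega_n}\frac{|Dk_n|}{|z|}\,dA<\varepsilon . \tag{5.1}$$
*Then $(k_n)$ is equicontinuous. Condition (5.1) holds if $\int_{\Omega_n}|Dk_n|^2$ is bounded.*

*Proof.* By (5.1), one of these rings contains a circle $|z|=r$ whose part in $\Omega_n$ has image of length less than $\varepsilon$. The image of the whole circle then has diameter at most $2\varepsilon+\operatorname{diam}k(\{|z|\le e^{-j_0}\})+o(1)$. So it bounds a small disc.

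The other side of this image curve has positive genus or contains at least two of the three distinguished image points. It therefore cannot be $k_n(\{|z|<r\})$. Hence $k_n(\{|z|<e^{-j_1-1}\})$ lies in the small disc, which proves equicontinuity.

For the last assertion, the square of the integral in (5.1) is at most $2\pi\int_{R_j\cap\Omega_n}|Dk_n|^2$, and the rings are disjoint. ∎

We also note that *a homeomorphism which is a uniform limit of homeomorphisms equivalent to $f_0$ is equivalent to $f_0$*. Indeed, $X^*$ deformation retracts onto a compact subsurface containing the boundary curves. Sufficiently close maps from this subsurface into $Y^*$ are homotopic relative to the set where they agree.

**For the rest of §5 and in §6, assume (P).** By Proposition 4.1 we may assume $\partial X\ne\emptyset$. Integrating $(t\Psi')'=(1+\gamma)\Psi'$ and using (G), we get
$$t\Psi'(t)\le C\Psi(t),\qquad \Psi(t)/t\to\infty\quad(t\to\infty). \tag{5.2}$$

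Take $f_n$ from Proposition 4.2. Let $h_n=f_n^{-1}$, and write $K_n,u_n,\Phi_n$ for the associated quantities on $Y_n$. We pass to subsequences freely. By (W),
$$\int_{Y_n}|Dh_n|^2=2\int_{X_n}K_{f_n}\,d\hat\sigma\le C .$$
By Lemma 5.1, $h_n$ converges uniformly to a continuous map $h:\overline Y\to\overline X$, with $h=f_0^{-1}$ on $\partial Y$. Put
$$U=h^{-1}(X)\subset Y,\qquad Z=Y\setminus U .$$

On a compact subset of $X$, the maps $f_n$ with $n$ large take values in a fixed compact subset of $Y$, because $h_n\to h$ uniformly and $h(\partial Y)=\partial X$. They are uniformly quasiconformal there by Lemma 2.2. By the Schwarz lemma for quasiconformal maps they are locally equicontinuous. So $f_n\to f$ locally uniformly on $X$.

Passing to the limit gives $h\circ f=\mathrm{id}_X$ and $f\circ h=\mathrm{id}_U$. By Lemma 2.1, $f:X\to U$ is a stationary diffeomorphism. By Fatou's lemma, $E(f)\le E(f_0)$. On a compact core of $X$, the map $f$ is homotopic in $Y$ to $f_n$ for large $n$. Hence
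$$U\text{ is connected, and }\pi_1(U)\to\pi_1(Y)\text{ is an isomorphism}. \tag{5.3}$$

Put $e_n=\Psi'(K_n)\eta(h_n)|(h_n)_w|^2$. By (1.1) and (5.2),
$$|\Phi_n|=e^{-u_n}e_n\le e_n,\qquad \int_{Y_n}e_n\,dA\le\int_{X_n}K_{f_n}\Psi'(K_{f_n})\,d\sigma\le C . \tag{5.4}$$
So $\Phi_n$ converges locally uniformly *on all of $Y$* to an integrable holomorphic differential $\Phi$. On $U$ it is the differential of $f$.

## 6. There are no hairs

**Proposition 6.1.** *The set $Z$ is empty.*

Suppose first that $\Phi\equiv0$. In local coordinates $|(h_n)_{\bar w}|^2\le C|\Phi_n|\to0$, so $h:Y\to\hat X$ is holomorphic and nonconstant. By stability of the local degree, each value of $h|_Y$ is a value of $h_n|_Y$ for large $n$. Thus $h(Y)\subset X$, as required.

From now on $\Phi\not\equiv0$. The next lemma is the key step.

**Lemma 6.2.** *Let $\phi\ge0$ belong to $C^1_c(Y)\cap W^{2,2}$. Suppose that, in natural coordinates of $\Phi$, we have $\phi_{yy}\ge0$ almost everywhere outside a compact subset of $U$. Suppose also that $\Phi(w_0)\ne0$ and that $\phi_{yy}\ge c>0$ near $w_0$. Then $w_0\notin\partial U$.*

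*Proof.* **Step 1: a differential inequality.** In natural coordinates of $\Phi_n$, (2.2) gives
$$\Delta_zV\,dA_z=\Big[\Big(\frac\beta\alpha V_x\Big)_x+\Big(\frac\alpha\beta V_y\Big)_y\Big]dx\,dy .$$
Put $q(u)=-dV/du=\gamma(\coth u)/(\sinh u\cosh u)$. For $u=u_n$, identity (2.3) becomes
$$\big(a(u)u_x\big)_x+\big(b(u)u_y\big)_y=-2\kappa\,\alpha\beta,\qquad a=1+q\tanh\tfrac u2,\quad b=1+q\coth\tfrac u2 .$$
By (P), $a$ is bounded on $(0,\infty)$ and $b$ is bounded on $[1,\infty)$. By (G), $b(u)\ge c/u^2$ on $(0,1]$.

For $0<\varepsilon<1$, choose a smooth nondecreasing $\omega$ with $\omega=0$ on $(0,\varepsilon/2]$ and $\omega=1$ on $[\varepsilon,\infty)$. Put
$$A(u)=\int_1^u\omega a,\qquad B(u)=\int_1^u\omega b ,$$
and write $B=B^+-B^-$. For fixed $\varepsilon$ the function $B^-$ is bounded. With constants independent of $\varepsilon$,
$$|A|+B^+\le C(1+u),\qquad \min(\coth u,1/\varepsilon)\le C(1+B^-),\qquad B^-(u)\le\int_{\min(u,1)}^1b . \tag{6.1}$$
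Moreover,
$$A(u_n)_{xx}+B(u_n)_{yy}=-2\omega\kappa\,\alpha\beta+\omega'\big(a\,(u_n)_x^2+b\,(u_n)_y^2\big)\ge-2\kappa^+\alpha\beta . \tag{6.2}$$

**Step 2: an integral bound for the distortion.** In this step $n$ is large, and $C$ does not depend on $n$ or $\varepsilon$. Let $D_x^n\phi$ and $D_y^n\phi$ be the forms $\phi_{xx}\,dx\,dy$ and $\phi_{yy}\,dx\,dy$ computed for $\Phi_n$. Let $D_y\phi$ be the second form computed for $\Phi$. In any holomorphic coordinate $w$, the densities of $D^n_x\phi$ and $D^n_y\phi$ are
$$2\phi_{w\bar w}\pm2\operatorname{Re}\Big[\frac{|\Phi_n|}{\Phi_n}\Big(\phi_{ww}-\frac{\Phi_n'}{2\Phi_n}\phi_w\Big)\Big].$$

By Hurwitz's theorem, $\Phi_n$ is locally a monic polynomial of bounded degree times a convergent zero-free factor. So these densities are bounded in $L^{3/2}$. They converge almost everywhere, and hence $D^n_y\phi\to D_y\phi$ in $L^1$. By (5.4), $0\le u_n\le\log^+e_n+\big|\log|\Phi_n|\big|$, so $u_n$ is bounded in $L^3(\operatorname{supp}\phi)$.

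Multiply (6.2) by $\phi$ and integrate by parts twice, outside discs of radius $r$ about the zeros of $\Phi_n$. Near a zero of order $m$, placed at $w=0$, the function $u_n+m\log|w|$ is smooth by (5.4). The boundary term there has absolute value at most
$$C\oint_{|w|=r}\big(\phi|\nabla u_n|+(1+u_n)|\nabla\phi|\big)\,ds\le Cm+o(1)\qquad(r\to0).$$
The total order of the zeros in $\operatorname{supp}\phi$ is bounded. Also $\int\kappa^+\alpha\beta\,dx\,dy\le\int_X\kappa^+d\sigma<\infty$. Therefore
$$\int A(u_n)\,D^n_x\phi+\int B(u_n)\,D^n_y\phi\ge-C .$$

By the first bound in (6.1) and Hölder's inequality, $\int B^-(u_n)\,D^n_y\phi\le C$. Since $B^-$ is bounded for fixed $\varepsilon$, it follows that
$$\limsup_{n\to\infty}\int B^-(u_n)\,D_y\phi\le C .$$
The negative part of $D_y\phi$ is supported in a compact subset of $U$. There $K_n$ is uniformly bounded, so $B^-(u_n)\le C$ by the third bound in (6.1). Now let $D=\{|w-w_0|<2\delta\}$ be a small disc on which $\phi_{yy}\geq c$. The second bound in (6.1) gives
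$$\limsup_{n\to\infty}\int_D\min(K_n,1/\varepsilon)\,dA\le C_1, \tag{6.3}$$
with $C_1$ independent of $\varepsilon$.

**Step 3: length and area.** Suppose $w_0\in\partial U$, so that $h(w_0)\in\partial X$. Shrink $D$ so that, for large $n$, $h_n(D)$ lies in a chart of $\hat X$ centred at $h(w_0)$. In this chart $h_n$ omits $0$, since $h_n(Y)=X$.

Choose $w_1\in U$ with $|w_1-w_0|<\delta$, and numbers $0<r_0<r_1<|h(w_1)|$. For large $n$ we have $|h_n(w_0)|<r_0$ and $|h_n(w_1)|>r_1$. So for each $r\in(r_0,r_1)$, the smooth level set $\{|h_n|=r\}$ meets $\{|w-w_0|<\delta\}$. It has no closed component in $D$, because the modulus of a local diffeomorphism omitting $0$ has no local extremum. Its length is therefore at least $\delta$.

Put $\Lambda=\log(r_1/r_0)$ and $S_n=D\cap\{r_0<|h_n|<r_1\}$. The coarea formula for $\log|h_n|$ gives
$$\delta\Lambda\le\int_{S_n}\frac{|Dh_n|}{|h_n|}\,dA=\int_{S_n}\frac{(2K_nJ_{h_n})^{1/2}}{|h_n|}\,dA .$$
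Injectivity gives $\int_{S_n}J_{h_n}|h_n|^{-2}\,dA\le2\pi\Lambda$. The energy bound and (W) give $\int_D\Psi(K_n)J_{h_n}\,dA\le C$. Apply Cauchy–Schwarz separately on $\{K_n\le1/\varepsilon\}$ and on $\{K_n>1/\varepsilon\}$, and let $n\to\infty$. By (6.3),
$$\delta\Lambda\le(4\pi C_1\Lambda)^{1/2}+\frac C{r_0}\Big(\sup_{t\ge1/\varepsilon}\frac t{\Psi(t)}\Big)^{1/2}.$$
Let $\varepsilon\to0$ and use (5.2). We get $\delta^2\Lambda\le4\pi C_1$, which is false for small $r_0$. ∎

*Proof of Proposition 6.1.* There are four steps.

**(i) A trajectory that meets $U$ lies in $U$.** If not, follow it from a point of $U$ to its first point $w_0$ in $Z$. Then $w_0\in\partial U$. Take natural coordinates centred at $w_0$ and a small $\delta>0$ such that $\{0\}\times[-2\delta,0)\subset U$. For small $\rho>0$, the rectangle $R=[-\rho,\rho]\times[-2\delta,-\delta]$ lies in $U$.

Let $\chi\ge0$ be smooth and supported in $(-\rho,\rho)$, with $\chi(0)>0$. Let $\ell\ge0$ be a $C^2$ function supported in $[-2\delta,\delta]$, with $\ell(y)=(\delta-y)_+^3$ for $y\ge-\delta$. Put $\phi=\chi(x)\ell(y)$. Then $\phi_{yy}\ge0$ outside $R$, and $\phi_{yy}(w_0)>0$. This contradicts Lemma 6.2.

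**(ii) If a zero $w_0$ of $\Phi$ lies in $Z$, then at least two of its prongs lie in $Z$.** By (i), each prong lies either in $U$ or in $Z$. Suppose at most one lies in $Z$. Near $w_0$, each sector between consecutive prongs is a half-plane $\{x>0\}$ in natural coordinates, and one of its two bounding prongs lies in $U$. Since $U$ is open, (i) shows that all points of the open sector near $w_0$ lie in $U$.

So near $w_0$ the set $Z$ is either $\{w_0\}$ or a single closed prong. The first case is impossible. Indeed, by (5.3) the preimage $\tilde U$ of $U$ in the universal cover $\mathbb D$ of $Y$ is a simply connected domain, so its complement has no isolated point.

In the second case, let $m\ge1$ be the order of the zero and put $\nu=2/(m+2)$. Choose a coordinate $w$ in which $Z\cap\{|w|<r\}=[0,r)$, and in which
$$\rho=|w|^{1/\nu},\qquad \theta=\nu^{-1}\arg w$$
are polar coordinates for the flat metric $|\Phi|$. Put
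$$\varphi=\rho\,S(\theta),\qquad S(\theta)=1-\nu^2-\cos\nu\theta .$$
As a function of $w$, $\varphi$ is single-valued, smooth off $0$, and homogeneous of degree $1/\nu\ge3/2$. Hence $\varphi\in C^1\cap W^{2,2}_{\rm loc}$. Its Hessian in the flat metric has eigenvalues $0$ and
$$\rho^{-1}(S+S'')=\rho^{-1}(1-\nu^2)(1-\cos\nu\theta)\ge0 .$$
So $\varphi_{yy}\ge0$. On the prong $(0,r)$ we have $\varphi=-\nu^2\rho$ and $|\varphi_y|=\nu^2$.

Choose $\delta>0$ so small that $\varphi+\delta<0$ on $[r/2,r)$. Let $\chi\ge0$ be a smooth cutoff supported in $\{|w|<r\}$ and equal to $1$ on $\{|w|\le r/2\}$. Put $\phi=\chi\cdot(\varphi+\delta)_+^3$. The part of $\operatorname{supp}\phi$ in $\{|w|\ge r/2\}$ is a compact subset of $U$. On $\{|w|<r/2\}$ we have $\phi_{yy}\ge6(\varphi+\delta)_+\varphi_y^2\ge0$. This lower bound is positive at points of the prong close to $w_0$, and those points belong to $\partial U$. Again Lemma 6.2 is contradicted.

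**(iii) $Z$ has empty interior.** Suppose $H$ is a component of the interior of $Z$. For compact $H'\subset H$, the sets $h_n(H')$ leave every compact subset of $X$. Since $\sigma(X)<\infty$, we get $\sigma(h_n(H'))\to0$. The functions $K_{f_n}$ on $X_n$ are uniformly integrable, by (5.2) and the energy bound. Hence
$$\int_{H'}|Dh_n|^2\le C\int_{h_n(H')}K_{f_n}\,d\sigma\to0 .$$
So $h$ has a constant value $x_0\in\partial X$ on $H$. By (i), the vertical flow preserves $Z$ and hence its interior. Thus every trajectory that meets $H$ lies in $H$.

The compact set $h^{-1}(x_0)$ contains $H$ and meets $\partial Y$ only at $y_0=f_0(x_0)$. Let $W$ be a small neighbourhood of $x_0$ in $\overline X$: a topological half-disc if $x_0$ lies on a boundary curve, and a disc if $x_0$ is a puncture. For large $n$, the set $N=f_n(W)$ contains $h^{-1}(x_0)$.

A cross-cut in $H$ would have both ends at $y_0$. Then $y_0$ would lie on a boundary curve, and the cross-cut would be a loop in the simply connected set $N\subset Y^*$. This contradicts Lemma 3.1(b). So by Lemma 3.1(a), almost every trajectory in $H$ is complete.

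If $y_0$ lies on a boundary curve, let $N'=N\cap Y$. If $y_0$ is a puncture, let $N'$ be the double cover of $N$ branched at $y_0$. In both cases $N'$ is simply connected, and $\Phi$ induces an integrable holomorphic differential on it. The complete trajectories of this differential fill a set of positive area. By Poincaré recurrence, one of them returns close to its starting point at arbitrarily large times. This contradicts (S).

**(iv) Conclusion.** Suppose $Z\ne\emptyset$. The set $Z$ is closed in $Y$. By (i) and (ii) it contains a vertical arc, and any vertical geodesic in $Z$ with an endpoint in $Y$ can be prolonged within $Z$.

Take a maximal vertical geodesic in $Z$ and lift it to the universal cover $\mathbb D$. By (S), the lift is an isometric embedding of an open interval. It cannot accumulate at a point of $\mathbb D$ in infinite time, because it is isometric. It cannot do so in finite time either, because it would then converge and could be prolonged.

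The lift is therefore a properly embedded line, and it separates $\mathbb D$. It misses $\tilde U$, which is connected by (5.3) and dense by (iii). This is a contradiction. ∎

**Proof of the Theorem in case (P).** By Proposition 6.1, $h:\overline Y\to\overline X$ is a continuous bijection, and hence a homeomorphism. So $f_n\to f=h^{-1}$ uniformly on $\overline X$, and $f\in\mathcal F(f_0)$. The map $f$ is stationary, has finite energy, and has an integrable differential. Proposition 3.2 completes the proof. ∎

## 7. Exponential growth and the corollaries

In case (E) the energy does not control $\|\Phi\|$. We therefore prove (1.2) by approximating $\Psi$ from below.

**Truncation.** For each integer $N\ge T$, choose $\delta_N>0$ with $\int_N^{N+\delta_N}\gamma(t)\,dt/t\le1$. Choose a smooth function $\gamma_N$ with

* $\gamma_N=\gamma$ on $[1,N]$,
* $c_0\le\gamma_N\le\gamma$ on $[N,\infty)$,
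* $\gamma_N=c_0$ on $[N+\delta_N,\infty)$.

Let $\Psi_N$ solve $t\Psi_N''=\gamma_N\Psi_N'$ and agree with $\Psi$ on $[1,N]$. Then $\Psi_N$ satisfies (P), and $ct\le\Psi_N(t)\le\Psi(t)$ with $c>0$ independent of $N$. For $t\ge N$,
$$\log^+\Psi_N'(t)\le\log^+\Psi'(N)+1+c_0\log t\le C\,\Psi_N(t)^{1/2}.$$
So the $\Psi_N$ satisfy (G) with uniform constants.

Let $E_N$ be the energy defined by $\Psi_N$, and let $f_N$ be its minimiser, given by case (P). Then $E_N(f_N)\le E(f_0)$. The inverses $f_N^{-1}$ have bounded Dirichlet integrals on $Y$, so they are equicontinuous by Lemma 5.1.

**Equicontinuity of $f_N$.** We verify (5.1) with $\Omega_N=X$. Work in a coordinate centred at any point of $\hat X$, and extend $K_{f_N}$ by $1$ outside $X$. By (W), the mean of $\Psi_N(K_{f_N})$ over $R_j$ is at most $Ce^{2j}$. Define $t_j$ by $\Psi(t_j)=Ce^{2j}$. For $N\ge t_j$, Jensen's inequality shows that the mean of $K_{f_N}$ over $R_j$ is at most $t_j$. By Cauchy–Schwarz,
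$$\Big(\int_{R_j\cap X}\frac{|Df_N|}{|z|}\,dA\Big)^2\le C\,t_j\operatorname{Area}f_N(R_j\cap X).$$
These areas sum to at most the area of $\hat Y$. On the other hand,
$$\int_{t_j}^{t_{j+1}}\frac{\Psi'(t)}{t\Psi(t)}\,dt\le\frac2{t_j},$$
so (E) gives $\sum1/t_j=\infty$. If (5.1) failed for some $N\geq t_{j_1}$, we would have $\varepsilon^2\sum_{j=j_0}^{j_1}1/t_j\le C$. This is impossible for large $j_1$.

**The limit.** A subsequence of $f_N$ therefore converges uniformly to a homeomorphism $f$, which is equivalent to $f_0$. By Lemma 2.2, $K_{f_N}$ is locally bounded in $X$, uniformly in $N$. So on each relatively compact open subset of $X$, the map $f_N$ is stationary for $\Psi$ itself once $N$ is large. By Lemma 2.1, $f_N\to f$ in $C^\infty_{\rm loc}(X)$, and $f$ is a stationary diffeomorphism. In particular $f\in\mathcal F(f_0)$, and (1.1) is holomorphic.

For any $g\in\mathcal F(f_0)$, case (P) gives
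$$E(g)\ge E_N(g)\ge\int_X\Big[\Psi_N(K_{f_N})+\frac{\Psi_N'(K_{f_N})}{2K_{f_N}}\Big(K\big(Dg\,(Df_N)^{-1}\big)-1\Big)\Big]\,d\sigma .$$
The integrands are nonnegative and converge almost everywhere. Fatou's lemma gives (1.2). Thus $f$ is a minimiser, and uniqueness follows as in the last paragraph of the proof of Proposition 3.2. This completes the proof of the Theorem. ∎

**Proofs of the corollaries.** Corollary 1 is the Theorem for Jordan domains with the Euclidean metric.

For Corollary 2, take $X=\mathbb D\setminus\{0\}$ and $Y=\mathbb D\setminus\{a\}$. Let $f_0$ be a smooth diffeomorphism of $\overline{\mathbb D}$ that fixes the circle pointwise and takes $0$ to $a$. Since $X^*$ deformation retracts onto the circle, all competitors are equivalent to $f_0$. By (F2), the minimiser is a Sobolev map across $0$.

For Corollary 3, apply the Theorem to a small coordinate disc $B$ and the Jordan domain $f(B)$. Replace $f$ on $B$ by the minimiser with the same boundary values. By (F2), the result is a homeomorphism of finite distortion, so it is an allowed modification. Hence $f|_B$ is itself a minimiser. By uniqueness it is a smooth diffeomorphism. ∎

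## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[AIMO] K. Astala, T. Iwaniec, G. Martin, J. Onninen, Extremal mappings of finite distortion, *Proc. London Math. Soc.* 91 (2005), 655–702.

[BLMM] V. Božin, N. Lakic, V. Marković, M. Mateljević, Unique extremality, *J. Anal. Math.* 75 (1998).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[GuT] A. Guerra, R. Tione, Stationary points of conformally invariant polyconvex energies, arXiv:2606.10586.

[IMO] T. Iwaniec, G. Martin, J. Onninen, On minimisers of $L^p$-mean distortion, *Comput. Methods Funct. Theory* 14 (2014).

[M] G. Martin, The Teichmüller problem for mean distortion, *Ann. Acad. Sci. Fenn. Math.* 34 (2009), 233–247.

[MM] G. Martin, M. McKubre-Jordens, Deformations with smallest weighted $L^p$ average distortion and Nitsche-type phenomena, *J. London Math. Soc.* 85 (2012).

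[MY1] G. Martin, C. Yao, The exponential Teichmüller theory: Ahlfors–Hopf differentials and diffeomorphisms, arXiv:2410.22667.

[MY2] G. Martin, C. Yao, $L^p$-extremal Teichmüller mappings between Riemann surfaces are diffeomorphisms, arXiv:2607.04051.

[MY3] G. Martin, C. Yao, Diffeomorphic solutions of Ahlfors–Hopf equations, arXiv:2510.19375.

[MY4] G. Martin, C. Yao, On the uniqueness of extremal mappings of finite distortion, arXiv:2207.05935.

[MY5] G. Martin, C. Yao, The Teichmüller problem for $L^p$-means of distortion, *Ann. Fenn. Math.* 47 (2022), 1099–1108.

[MY6] G. Martin, C. Yao, Integrable distortion II: the $p$-Weil–Petersson variational problem, arXiv:2610.34007.

[Mo] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[RS] E. Reich, K. Strebel, Extremal quasiconformal mappings with given boundary values, in *Contributions to Analysis*, Academic Press, 1974.

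[S] K. Strebel, *Quadratic Differentials*, Springer, 1984.

[SY] R. Schoen, S.-T. Yau, On univalent harmonic maps between surfaces, *Invent. Math.* 44 (1978), 265–278.

[Z] Y. Zhu, Uniqueness of diffeomorphic minimizers of $L^p$-mean distortion, arXiv:2507.20597.
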